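# Pointwise ergodic theorems for singular spherical averages on semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a semisimple Lie group with maximal compact subgroup $K$. We prove the maximal inequality and the pointwise ergodic theorem in $L^p$, $p>2$, for the averages over the double cosets $KgK$, with no restriction on $g$ and no spectral gap assumption. The theorem holds in $L^2$ if and only if no factor of $G$ is locally isomorphic to some $SL_m(\mathbb R)$. For simple $G$ of rank $r\ge2$ and $g$ away from the walls, the exact range is $p>n/(n-r)$, where $n=\dim G/K$.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre and no compact factors. Write $G=K\exp(\mathfrak a^+)K$, where $\mathfrak a^+$ is the closed positive chamber of a Cartan subspace $\mathfrak a$. Put $r=\dim\mathfrak a$ and $n=\dim G/K$.

An *action* means a Borel, measure-preserving right action of $G$ on a standard $\sigma$-finite space $(\Omega,\mu)$. The spherical averages are
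$$A_Hf(x)=\int_K\int_K f(xke^Hk')\,dk\,dk',\qquad H\in\mathfrak a.$$
They are singular, since $Ke^HK$ has codimension at least $r$. Let $P$ be the projection onto the $G$-invariant functions. We write $H\to\infty$ when the component of $H$ in every simple factor tends to infinity.

For $1\le p<\infty$, call a closed set $\mathcal S\subset\mathfrak a^+$ **$p$-good** if both of the following hold.

* **(M)** $\|\sup_{H\in\mathcal S}A_H|f|\|_p\le C\|f\|_p$ for every action and every Borel $f\in L^p$.
* **(C)** If $\mu$ is a probability measure and $f\in L^p$, then for almost every $x$, $A_Hf(x)\to Pf(x)$ as $H\to\infty$ in $\mathcal S$.

The problem is to decide which families are $p$-good. It is the analogue, for actions of $G$, of the spherical maximal theorems of Stein and Bourgain. See [N3] for a survey.

### Previous results

* In rank one with $n\ge3$, Nevo [N1, N2] and Nevo–Stein [NS] proved the maximal and pointwise ergodic theorems for $p>n/(n-1)$. This excludes $SL_2(\mathbb R)$.
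* For complex groups, Cowling and Nevo [CN] proved them along a fixed regular ray, for $p$ above an explicit exponent.
* For convolution on a rank-one symmetric space, including the hyperbolic plane, Ionescu [Io] proved the maximal inequality for $p>n/(n-1)$. The recent refinements [CSWY, WZ, DP] also concern convolution in rank one.
* For general $G$, pointwise theorems are known for absolutely continuous averages such as balls [MNS, GN].

To my knowledge, the problem has remained open for general actions of $SL_2(\mathbb R)$, and for real groups of higher rank such as $SL_3(\mathbb R)$, even along one ray. I know of no result for the full $r$-parameter family on any simple group of higher rank.

### New results

**Theorem 1.** For every $G$, the whole chamber $\mathfrak a^+$ is $p$-good for all $2<p<\infty$.

Every bi-$K$-invariant probability measure is a mixture of the $A_H$. So *every* family of such measures satisfies the maximal inequality for $p>2$. If its mass escapes to infinity in each factor, it also satisfies the pointwise ergodic theorem.

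**Theorem 2.** If no simple factor of $G$ is locally isomorphic to any $SL_m(\mathbb R)$, $m\ge2$, then there is $p_G<2$ such that $\mathfrak a^+$ is $p$-good for $p_G<p<\infty$. Otherwise there are an ergodic probability-preserving action and $0\le f\in L^2$ with $\limsup_{H\to\infty}A_Hf(x)=\infty$ for every $x$.

Let $m_\alpha$ denote the multiplicities of the restricted roots.

**Theorem 3.** Let $G$ be simple with $r\ge2$, and let $p<\infty$.

(a) The set $\{H:\alpha(H)\ge1\text{ for all simple }\alpha\}$ is $p$-good if and only if $p>n/(n-r)$.

(b) For any unit vector $e\in\mathfrak a^+$, regular or singular, the ray $\{te:t\ge1\}$ is $p$-good for $p>1+1/d(e)$, where
$$d(e)=\min_{0\ne v\in\mathfrak a}\ \sum_{\alpha>0,\ \alpha(e)\alpha(v)\ne0}m_\alpha\ \ge 1.$$

I do not claim that $p_G$ or the exponent in (b) is optimal.

### Method

The starting point is the scheme of Wang and Zhang [WZ] for lacunary means on hyperbolic space. Dyadic scales near the origin are handled by multiplier decay and comparison with the heat semigroup. Unit scales at infinity are summed by exponential decay. They point out that their multiplier estimates rely on an explicit formula, which is unavailable in higher rank.

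We replace that formula by an energy estimate for a first-order system (§3). Such systems were used for the Dunkl kernel with regular spectral parameter in [RJ, La]. For other bounds on spherical functions see [DKV, Ma, BMMP]. We need a bound that stays uniform when the spatial and spectral variables both become singular.

This bound gives an $L^2$ gain outside thin tubes around the edges of the chamber. Inside the tubes we use local smoothing [MSS] on $SL_2$-subgroups. The use of such subgroups follows the method of rotations in [BN].

## 2. Preliminaries

Until §7, $G$ is simple. Identify $\mathfrak a$ with its dual by the Killing form. The root system $\Sigma$ is irreducible and possibly nonreduced. Let $W$ be its Weyl group and $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$. Recall that $\sum_{\alpha>0}m_\alpha=n-r$.

Write $\pi(g)f(x)=f(xg)$ and $\pi(K)=\int_K\pi(k)\,dk$. Since $A_H=A_H\pi(K)$, we may assume $f$ is $K$-invariant. We write $F(H)=A_Hf$; this is a $W$-invariant function of $H$. Implicit constants never depend on the action, on $f$, or on the spectral parameter.

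Call $f$ *nice* if $f=\int_G\theta(g)\pi(g)f_0\,dg$, with $\theta\in C_c^\infty(G)$ and $f_0$ bounded and integrable. Nice functions are dense in $L^p$ for $p<\infty$. For them, $H\mapsto A_Hf(x)$ is Lipschitz, uniformly in $x$. We first prove the maximal inequalities for nice functions and remove this restriction in §7.

**Spectral theory.** On the $K$-invariant part of $L^2(\Omega)$ the $A_H$ have a joint spectral resolution. In it, $A_H$ is multiplication by $\varphi_\lambda(H)$, where $\varphi_\lambda$ runs over the positive definite spherical functions. The constant function $1$ corresponds to $P$. Let $\nu_f$ be the spectral measure of $f$.

Write $\lambda=\xi+i\zeta$ with $\xi\in\mathfrak a^+$, and put $\Lambda=1+|\xi|$. By the Helgason–Johnson theorem, $\zeta\in\mathcal C:=\operatorname{conv}(W\rho)$; see [He, Ch. IV]. The eigenvalue of $-\Delta$ on $\varphi_\lambda$ is real and equals $q=|\xi|^2-|\zeta|^2+|\rho|^2$. Thus $1+q\asymp\Lambda^2$.

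Given $c_0>0$, call $\lambda$ *gapped* if $\zeta\in(1-c_0)\mathcal C$. If $r\ge2$, we can and do fix $c_0$ so that every positive definite $\varphi_\lambda\ne1$ is gapped. This is quantitative property (T); see [Co] and [Kn, Theorem 8.48].

If $r=1$, take $c_0=1/2$. A parameter that is not gapped then has $\xi=0$ and $0\le q\le|\rho|^2$. The radial equation is $\varphi''+b\varphi'+q\varphi=0$ with $b\ge2|\rho|$, so $(\varphi'^2+q\varphi^2)'=-2b\varphi'^2$. Therefore
$$\int_0^\infty|\varphi_\lambda'|^2\lesssim1\qquad(r=1,\ \lambda\text{ not gapped}).\tag{1}$$

**A first-order system.** By Opdam's theorem ([Op, Theorem 3.15]; see also [Sc]), there is a real analytic function $\mathcal G_\lambda$ on $\mathfrak a$, holomorphic in $\lambda$, with $\mathcal G_\lambda(0)=1$ and
$$\partial_v\mathcal G_\lambda(H)+\sum_{\alpha>0}\frac{m_\alpha\alpha(v)}{1-e^{-2\alpha(H)}}\big(\mathcal G_\lambda(H)-\mathcal G_\lambda(s_\alpha H)\big)=\langle i\lambda+\rho,v\rangle\,\mathcal G_\lambda(H).$$
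Its $W$-average is $\varphi_\lambda$.

Put $\Phi_w(H)=\mathcal G_\lambda(w^{-1}H)$ and $\Phi=(\Phi_w)_{w\in W}$. Using $w\rho+\rho=\sum_{\alpha>0,\,w^{-1}\alpha>0}m_\alpha\alpha$, we obtain in the open chamber
$$\partial_v\Phi_w=\langle iw\lambda-\rho,v\rangle\Phi_w-\sum_{\alpha>0}\frac{m_\alpha\alpha(v)}{e^{2\alpha(H)}-1}(\Phi_w-\Phi_{s_\alpha w})+\sum_{\substack{\alpha>0\\ w^{-1}\alpha>0}}m_\alpha\alpha(v)\Phi_{s_\alpha w}.\tag{2}$$
In the last sum, $s_\alpha w$ is strictly longer than $w$.

**Local smoothing [MSS].** For $2<p<\infty$ there is $\gamma\in(1/p,1/2)$ with the following property. If $J$ is a bounded interval, $l\ge0$, and $h$ has frequency $\asymp2^l$ on $\mathbb R^2$, then
$$\|e^{\pm it\sqrt{-\Delta}}h\|_{L^p(\mathbb R^2\times J)}\lesssim2^{l(1/2-\gamma)}\|h\|_p.\tag{3}$$

## 3. A uniform bound for spherical functions

Define
$$D(H,\xi)=\min_{w\in W}\sum_{\substack{\alpha>0\\|\alpha(H)\alpha(w\xi)|\ge1}}m_\alpha,\qquad I(H,\xi)=\int_0^1D(tH,\xi)\,\frac{dt}t.$$
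Since $0\le D\le n$,
$$I(sH,\xi)\ge I(H,\xi)-n\log(1/s)\qquad(0<s\le1).\tag{4}$$

**Proposition 4.** For gapped $\lambda$ and all $H\in\mathfrak a^+$,
$$|\Phi(H)|^2\lesssim e^{-c|H|}e^{-I(H,\xi)}.$$
This holds for any $c_0>0$, with constants depending only on $G$ and $c_0$.

*Proof.* Both sides are continuous, so assume $H$ is regular.

*Case $|H|\le1$.* Put $Y(t)=\Phi(tH)$ for $0<t\le1$, and $\theta_w=\langle w\xi,H\rangle$. By (2),
$$Y_w'=i\theta_wY_w-\frac1{2t}\sum_{\alpha>0}m_\alpha(Y_w-Y_{s_\alpha w})+O(|Y|).$$
So $E=|Y|^2$ satisfies
$$E'=-\frac1{2t}\sum_{w,\alpha}m_\alpha|Y_w-Y_{s_\alpha w}|^2+O(E).\tag{5}$$
For each pair $(w,\alpha)$ put
$$\omega=\theta_w-\theta_{s_\alpha w}=\frac{2\alpha(H)\alpha(w\xi)}{|\alpha|^2},\qquad Z=Y_w\overline{Y_{s_\alpha w}}.$$
Call the pair *fast* at time $t$ if $t|\omega|\ge L$, where $L$ is a large constant. This condition is invariant under $w\mapsto s_\alpha w$. Let
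$$d(t)=\min_w\sum_{\alpha:\,(w,\alpha)\text{ fast}}m_\alpha,\qquad b(t)=\sum_{\rm fast}\frac1{t^2|\omega|}.$$
Then $tb(t)\lesssim1/L$ and $\int_0^1b\lesssim1/L$. Discarding from (5) the pairs that are not fast gives
$$E'\le-\frac{d(t)}tE+\frac1t\sum_{\rm fast}m_\alpha\operatorname{Re}Z+CE.$$
Since $Z'=i\omega Z+O(E/t)$,
$$\Big(\frac{\operatorname{Im}Z}{t\omega}\Big)'=\frac{\operatorname{Re}Z}t+O\Big(\frac E{t^2|\omega|}\Big).$$
Set $\widetilde E=E-\sum_{\rm fast}m_\alpha\operatorname{Im}Z/(t\omega)$. For $L$ large, $|\widetilde E-E|\le Ctb(t)E\le E/2$. On an interval where the set of fast pairs is constant, it follows that
$$\widetilde E'\le\Big(-\frac{d(t)}t+C+Cb(t)\Big)\widetilde E.$$
That set changes a bounded number of times, and each change multiplies $\widetilde E$ by at most $3$. Also $E(0)=|W|$. Hence $E(1)\lesssim\exp(-\int_0^1d(t)\,dt/t)$. Finally $d(t)\ge D(ctH,\xi)$ for a fixed $c\in(0,1)$, and (4) finishes this case.

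*Case $|H|=R>1$.* Put $v=H/R$ and $Y_w(t)=B^{\operatorname{length}(w)}\Phi_w(tv)$ for $t\ge1$, with $B$ a large constant. We examine the three terms of (2) in these coordinates.

* The first coefficient has real part $-\langle w\zeta+\rho,v\rangle\le-c_0\langle\rho,v\rangle\le-2c_1$, for a fixed $c_1>0$.
* The second term is $O_B(|Y|/t)$, because $a/(e^{2ta}-1)\le1/(2t)$ for $a>0$.
* The third term is $O(|Y|/B)$, because it involves only longer elements.

For $B$ large we get $|Y|'\le(-c_1+C/t)|Y|$. Thus $|\Phi(H)|\lesssim R^Ce^{-c_1R}|\Phi(v)|$. Apply the first case to $v$, use (4), and absorb the powers of $R$ into the exponential. ∎

Put $\iota=0$ if $\mathfrak g\cong\mathfrak{sl}_{r+1}(\mathbb R)$, and $\iota=1$ otherwise.

**Lemma 5.** If $U,V\subset\mathfrak a$ are subspaces of codimensions $a,b\ge1$, then
$$\sum_{\alpha>0,\ \alpha\notin U\cup V}m_\alpha\ge a+b-1+\iota.$$

*Proof.* The span of $\Sigma\setminus V$ is invariant under $s_\beta$ for $\beta\in\Sigma\cap V$, because $s_\beta$ preserves $V$. It is also invariant for $\beta\in\Sigma\setminus V$, because it contains $\beta$. By irreducibility it is all of $\mathfrak a$. So some root lies outside $U\cup V$.

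If $a>1$, adjoining such a root to $U$ lowers $a$ by one and lowers the sum by at least one. The same applies to $V$. It remains to take $a=b=1$, suppose the sum equals $1$, and show $\iota=0$.

Let $\pm\beta$ be the only roots outside $U\cup V$, so $m_\beta=1$. A plane through $\beta$ contains at most three root lines: that of $\beta$, one in $U$, and one in $V$. If $r\ge2$ and $\Sigma$ has more than one root length, every root lies in a plane with at least four root lines. So $\Sigma$ is reduced and simply laced. For $r=1$ this is immediate.

Suppose the Dynkin diagram has a branch node. All roots are conjugate, so choose a base with $\beta$ at that node. Let $u,v$ be linear forms with kernels $U,V$ and $u(\beta)=v(\beta)=1$. For each of the three neighbours $\beta'$ of $\beta$, the product $uv$ vanishes at both $\beta'$ and $\beta+\beta'$. Hence $(u,v)(\beta')$ is $(0,-1)$ or $(-1,0)$. Two neighbours $\beta',\beta''$ give the same pair. Then $uv=-1$ at the root $\beta+\beta'+\beta''$, a contradiction.

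So $\Sigma=A_r$ with multiplicity one, that is, $\mathfrak g\cong\mathfrak{sl}_{r+1}(\mathbb R)$. ∎

Let $h_1\ge\dots\ge h_r$ be the values of the simple roots at $H$, and $\ell_1\ge\dots\ge\ell_r$ their values at $\xi$. Put
$$\Psi_L(H)=e^{-c|H|}\prod_{a=1}^r(1+Lh_a)^{-1},$$
where $c>0$ is sufficiently small.

**Corollary 6.** For gapped $\lambda$, $H\in\mathfrak a^+$ and each fixed $m\ge0$,
$$|\Phi(H)|^2+\Lambda^{-2m}|\nabla^m\varphi_\lambda(H)|^2\lesssim\Psi_\Lambda(H).\tag{6}$$
Moreover,
$$|\varphi_\lambda(H)|^2\lesssim(1+L|H|)^{-1}\Psi_L(H)\tag{7}$$
holds for $0<L\le\ell_2$ if $r\ge2$, and for $0<L\le\Lambda$ if $\iota=1$.

*Proof.* Let $U$ be spanned by the simple roots giving $h_{a+1},\dots,h_r$, and $V$ by those giving $\ell_{b+1},\dots,\ell_r$. A root outside $U\cup wV$ satisfies $|\alpha(H)\alpha(w\xi)|\ge h_a\ell_b$. By Lemma 5, $D(tH,\xi)\ge a+b-1+\iota$ whenever $th_a\ell_b\ge1$. Integrating in $t$ with $b$ fixed gives
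$$e^{-I(H,\xi)}\lesssim(1+h_1\ell_b)^{1-b-\iota}\prod_a(1+h_a\ell_b)^{-1}.$$
Take $b=1$ and $b=2$, and note that $h_1\asymp|H|$. Replacing $\ell_1$ by $\Lambda$ costs a power of $1+|H|$, which the exponential absorbs. This proves (7) and the case $m=0$ of (6).

Interior elliptic estimates on $G/K$ bound $\Lambda^{-m}|\nabla^m\varphi_\lambda|$ by the supremum of $|\varphi_\lambda|$ on a ball of radius $1/\Lambda$. The Cartan projection is $1$-Lipschitz, so $\Psi_\Lambda$ varies by a bounded factor on such a ball. ∎

Since $|\varphi_\lambda|\le1$, the same elliptic estimate gives $|\nabla\varphi_\lambda|\lesssim\Lambda$ for every positive definite $\varphi_\lambda$.

## 4. Smoothing in root directions

Fix a root $\alpha$ and put $H_\alpha=\alpha/|\alpha|^2$. A root vector and its image under the Cartan involution generate a subgroup $S$, locally isomorphic to $SL_2(\mathbb R)$ and with finite centre. It commutes with $\exp(\ker\alpha)$, and $K_S=S\cap K$ is maximal compact in it.

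The operator $U_s=\pi(K_S)\pi(e^{sH_\alpha})\pi(K_S)$ averages over hyperbolic circles of radius $|s|$. For $K$-invariant $f$,
$$A_Hf=\pi(K)\,\pi(e^{H-\alpha(H)H_\alpha})\,U_{\alpha(H)}f.\tag{8}$$
Consequently
$$\|F(H+uH_\alpha)-F(H)\|_p\le\|(U_{\alpha(H)+u}-U_{\alpha(H)})f\|_p.\tag{9}$$
The right side depends on $H$ only through $\alpha(H)$. We may therefore integrate it along any line on which $\alpha$ is nonconstant.

**Lemma 7.** For $2<p<\infty$ there is $\kappa\in(0,1)$ such that, for $0<\delta\le1$ and $|u|\le\delta/2$,
$$\int_{|s|\ge\delta}\|(U_{s+u}-U_s)f\|_p^p\,ds\lesssim|u|\,(|u|/\delta)^\kappa\,\|f\|_p^p.$$

*Proof.* Since $U_{-s}=U_s$, we consider only $s>0$.

*Step 1: Euclidean circles.* For a smooth weight $b$ put $V(z,t)=\int_0^{2\pi}h(z+te^{i\theta})b(\theta)\,d\theta$. By stationary phase, the Fourier transform of $b\,d\theta$ is $\sum_\pm e^{\pm i|y|}a_\pm(y)$ for $|y|\ge1$, with symbols $a_\pm$ of order $-1/2$.

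By (3), on $t\asymp1$ the part of $V$ at frequency $2^l$ has $L^p$ norm $\lesssim2^{-l\gamma}\|b\|_{C^m}\|h\|_p$, for a fixed $m$. Its gradient obeys the same bound times $2^l$. Cut at frequency $1/\sigma$ and rescale. For $a>0$ and $0<\sigma\le1$, this gives $V=V_0+V_1$ on $\mathbb R^2\times\{t\asymp a\}$ with
$$\|V_0\|_p+\sigma a\|\nabla V_1\|_p\lesssim a^{1/p}\sigma^\gamma\|b\|_{C^m}\|h\|_p.\tag{10}$$

*Step 2: hyperbolic circles.* In the upper half-plane, the mean of $h$ over the circle of radius $s$ about $z=z_1+iz_2$ equals $V(\Theta(z,s))$, where
$$\Theta(z,s)=(z_1+iz_2\cosh s,\ z_2\sinh s),\qquad b=b_s(\theta)=\frac1{2\pi(\cosh s+\sinh s\sin\theta)}.$$
The map $\Theta$ is injective with Jacobian $z_2$.

Fix $s_0>0$, and put $\delta_0=\min(1,s_0)$, $J=[s_0,s_0+\delta_0]$ and $a=\sinh s_0$. Let $z\in Q=[0,1]\times[1,2]$ and $|u|\le\delta_0/2$. For $s$ within $\delta_0/2$ of $J$ we have $z_2\sinh s\asymp a$ and $|\partial_s\Theta|\lesssim a/\delta_0$. For a weight $b$ independent of $s$, (10) with $\sigma=|u|/\delta_0$ therefore gives
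$$\|V(\Theta(z,s+u))-V(\Theta(z,s))\|_{L^p(Q\times J)}\lesssim a^{1/p}\sigma^\gamma\|b\|_{C^m}\|h\|_p.$$
Expand $b_s=\sum_kc_k(s)e^{ik\theta}$. The denominator of $b_s$ is at least $e^{-s}$, so $|c_k|+|c_k'|\lesssim e^{Cs}(1+|k|)^{-m-2}$. The increments of the $c_k$ contribute $O(e^{Cs_0}|u|a^{1/p}\|h\|_p)$ in total. So the increment of the hyperbolic mean has $L^p(Q\times J)$ norm $\lesssim e^{Cs_0}\delta_0^{1/p}\sigma^\gamma\|h\|_p$.

Now use Calderón's transference argument. For $x\in\Omega$, apply this bound to $h(g\cdot i)=f(xg)$, $g\in S$, cut off to the hyperbolic ball of radius $s_0+C$ about $i$. That ball has Euclidean area $O(e^{2s_0})$. Taking $p$-th powers and integrating in $x$ yields
$$\int_J\|(U_{s+u}-U_s)f\|_p^p\,ds\lesssim e^{Cs_0}|u|\,(|u|/\delta_0)^{\gamma p-1}\|f\|_p^p.\tag{11}$$

*Step 3: large radii.* Apply §§2–3 to the group $S$. For gapped $\lambda$ and $s\ge1$, (6) gives
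$$|\varphi_\lambda(s+u)-\varphi_\lambda(s)|^2\lesssim e^{-cs}\Lambda^{-1}\min(1,u^2\Lambda^2)\le e^{-cs}|u|.$$
For the other $\lambda$, the integral of the left side over $s\ge1$ is $O(u^2)$, by (1). The spectral theorem and interpolation with the trivial $L^\infty$ bound give, for $R\ge1$,
$$\int_R^\infty\|(U_{s+u}-U_s)f\|_p^p\,ds\lesssim(u^2+|u|e^{-cR})\|f\|_p^p.$$
Sum (11) over dyadic intervals covering $[\delta,1]$ and unit intervals covering $[1,R]$. Since $\gamma p>1$, the choice $R=1+c'\log(1/|u|)$ with $c'$ small proves the lemma. ∎

## 5. The maximal inequality on the whole chamber

Let $\mathcal R_0=\{H\in\mathfrak a^+:|H|\ge1\}$ and $\mathcal R_k=\{H\in\mathfrak a^+:2^{-k}\le|H|<2^{1-k}\}$ for $k\ge1$. Define
$$M_0f=\sup_{k\ge0}\ \sup_{H\in\mathcal R_k}2^{kr}\int_{B(H,2^{-k})}A_{H'}|f|\,dH'.$$

**Lemma 8.** $M_0$ is bounded on $L^p$ for $1<p<\infty$.

*Proof.* The terms with $k\ge1$ are controlled by Wiener's maximal ergodic theorem for $\exp\mathfrak a$, composed on both sides with $\pi(K)$.

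Let $k=0$ and $r\ge2$. By (6), $\|A_H-P\|_{2\to2}\lesssim e^{-c|H|}$. In particular $P$ is a positive contraction on each $L^p$. By interpolation, $\|A_H-P\|_{p\to p}\lesssim e^{-c_p|H|}$. The supremum is at most $CP|f|+\int_{\mathfrak a}\big|(A_H-P)|f|\big|\,dH$, which is therefore bounded in $L^p$.

Let $k=0$ and $r=1$. We use (8) and the horocycle argument of [BN]. The unipotent element $n_y\in S$ moves the base point a distance $s$, where $y=2\sinh(s/2)$. For $R\ge0$ and $Y=2\sinh\frac{R+1}2$, a change of variables gives
$$\int_R^{R+1}U_s|f|\,ds\lesssim\pi(K_S)\,\frac1Y\int_0^Y\pi(n_y)\pi(K_S)|f|\,dy.$$
The maximal ergodic theorem for the flow $n_y$ finishes the proof. ∎

Choose $\chi\in C_c^\infty(B(0,1/2))$ with integral $1$ and vanishing moments of orders $1,\dots,r$. Put $\chi_\tau=\tau^{-r}\chi(\cdot/\tau)$ and $\psi=\chi-\chi_2$, and define $\psi_\tau$ likewise. With convolution on $\mathfrak a$, set
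$$T_{k,j}f=\sup_{H\in\mathcal R_k}|F*\psi_{2^{-k-j}}(H)|.$$
These operators are uniformly bounded on $L^\infty$. For nice $f$, telescoping gives
$$\sup_H|A_Hf|\lesssim M_0f+\sum_{j\ge1}\sup_kT_{k,j}f,\qquad\text{and also}\qquad\sup_kT_{k,j}f\lesssim2^{jr}M_0f.\tag{12}$$

**Proposition 9.** Suppose $2<p<\infty$, or $p=2$ and $\iota=1$. Then $\|T_{k,j}f\|_p\lesssim2^{-cj}\|f\|_p$ for some $c>0$, uniformly in $k$.

*Proof.* Let $\kappa$ be as in Lemma 7, or $\kappa=1$ if $p=2$. Put
$$N=2^j,\qquad\delta=2^{-k},\qquad\tau=\delta/N,\qquad\varepsilon=\kappa/(4r),\qquad\eta=N^\varepsilon\tau.$$
By (12) we may assume $N$ is large, so $\tau\ll\eta\ll\delta$.

First let $p>2$. Split the supremum into $T^{\rm edge}$, over $h_2\le\eta$, and $T^{\rm int}$, over $h_2>\eta$. If $r=1$, the whole supremum is $T^{\rm edge}$.

**Near the edges.** If $h_2\le\eta$, then $B(H,\tau)$ lies in one of the $r$ tubes
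$$\mathcal T=\{te+Z:\ t\ge\delta/2,\ Z\perp e,\ |Z|\le C\eta\},$$
where $e$ is a unit vector along an edge of the chamber. Since $\int\psi=0$, Jensen's inequality gives
$$|F*\psi_\tau(H)|^p\lesssim\tau^{-2r}\int_{|v|\le2\tau}\int_{\mathcal T}|F(H'+v)-F(H')|^p\,dH'\,dv.$$
By Lemma 5 there is a basis of roots $\beta_1,\dots,\beta_r$ with $\beta_i(e)\ne0$ for all $i$. Write $v=\sum u_iH_{\beta_i}$ with $|u_i|\lesssim\tau$, and pass from $H'$ to $H'+v$ in $r$ steps.

Fix $Z$ and $v$. At the $i$-th step, the value of $\beta_i$ is an affine function of $t$ with slope $\beta_i(e)$, and it has modulus at least $c\delta$. So (9) and Lemma 7 give
$$\int_{\delta/2}^\infty\|F(te+Z+v)-F(te+Z)\|_p^p\,dt\lesssim\tau N^{-\kappa}\|f\|_p^p.$$
Integrating in $Z$ and $v$, we obtain
$$\|T^{\rm edge}f\|_p^p\lesssim\tau^{-r}\eta^{r-1}\,\tau N^{-\kappa}\|f\|_p^p\le N^{-\kappa/2}\|f\|_p^p.$$

**Away from the edges.** Here $r\ge2$. By interpolation with $L^\infty$, a power gain in $L^2$ suffices. Invariant functions are annihilated, so we may assume the spectrum of $f$ is gapped.

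Let $\mathcal R'$ be the set of $H\in\mathfrak a^+$ with $|H|\ge\delta/2$, and also $|H|\le4\delta$ if $k\ge1$. Using the simple roots as coordinates,
$$J(L):=\tau^{-r}\int_{\mathcal R'}\Psi_L\lesssim(\tau L)^{-r}\log^r(2+N\tau L).\tag{13}$$
Reflecting a point into $\mathfrak a^+$ does not increase its distance to $H\in\mathfrak a^+$. So $W$-invariance and Cauchy–Schwarz give
$$|F*\psi_\tau(H)|^2\lesssim\tau^{-r}\int_{B(H,\tau)\cap\mathfrak a^+}|F|^2\le\tau^{-r}\int_{\mathcal R'}|F|^2.\tag{14}$$
By the moment conditions and Poincaré's inequality, (14) also holds with $\tau^r\nabla^rF$ in place of $F$ on the right.

We split $f$ into three spectral pieces and bound the squared $L^2$ operator norm on each.

*(i) $\tau\Lambda\le N^{-\varepsilon/(2r)}$.* The derivative form of (14), with (6) and (13), gives the bound
$$\sup_\Lambda\,(\tau\Lambda)^{2r}J(\Lambda)\lesssim N^{-\varepsilon/2}\log^rN.$$

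*(ii) Not (i), and $\ell_2\ge1/\eta$.* By (14), and (7) with $L=1/\eta$, the bound is
$$(\eta/\delta)J(1/\eta)\lesssim N^{(r+1)\varepsilon-1}\log^rN\le N^{-1/2}\log^rN.$$

*(iii) Not (i), and $\ell_2<1/\eta$.* Now $\xi$ is within $O(1/\eta)$ of an edge $\mathbb R_+e$. After a further spectral splitting into $r$ pieces, we may take $e$ fixed. We may also fix two simple roots $\alpha',\alpha''$ and restrict to those $H$ at which both exceed $\eta$.

Write $F=|W|^{-1}\sum_wF_w$, where $F_w(H)$ is obtained by applying the spectral multiplier $\Phi_w(H)$ to $f$. Fix $w$. In the two-dimensional space on which all the other simple roots vanish, choose a unit vector $v\perp we$. Then $|\langle w\xi,v\rangle|\lesssim1/\eta$.

Let $\mathcal O$ be the set of regular points of $\mathcal R'$ where $\alpha',\alpha''>\eta/2$. Every positive root with $\alpha(v)\ne0$ exceeds $\eta/2$ on $\mathcal O$. Hence (2) gives
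$$|\partial_v\Phi_w|\lesssim\eta^{-1}|\Phi|\quad\text{on }\mathcal O.\tag{15}$$
Each regular point of $B(H,\tau)\cap\mathfrak a^+$ is the centre of a segment in $\mathcal O$ with direction $v$ and length $c\eta$. Each line meets $B(H,\tau)$ in length at most $2\tau$. The one-dimensional Sobolev inequality along these lines gives
$$\int_{B(H,\tau)\cap\mathfrak a^+}|F_w|^2\lesssim\frac\tau\eta\int_{\mathcal O}\big(|F_w|^2+\eta^2|\partial_vF_w|^2\big).$$
The right side is independent of $H$. By (14), (15) and (6), the bound for this piece is
$$N^{-\varepsilon}J\big(N^{-\varepsilon/(2r)}/\tau\big)\lesssim N^{-\varepsilon/2}\log^rN.$$
This completes the case $p>2$.

**The case $p=2$, $\iota=1$.** The arguments in (i) and (ii) did not use $h_2>\eta$. Outside (i) we have $\Lambda\ge1/\eta$, so (7) now holds with $L=1/\eta$. Thus these two arguments cover all gapped parameters and all of $\mathcal R_k$. If $r=1$, the remaining parameters contribute $O(\tau)$, by (1) and the derivative form of (14). ∎

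**Proposition 10.** Under the same hypotheses, $\|\sup_kT_{k,j}f\|_p\lesssim2^{-c'j}\|f\|_p$ for some $c'>0$.

*Proof.* It suffices to take $k\ge1$. Let $\mathcal H_t$ be the operator with multiplier $e^{-t(1+q)}$. It is $e^{-t}$ times averaging against the heat kernel of $G/K$, so it contracts every $L^p$. For an integer $l\ge1$ put
$$Q_k=\mathcal H_{4^{-k-l}}-\mathcal H_{4^{-k+l}}.$$
The multipliers $q_k$ of these operators lie in $[0,1]$, and $\sum_kq_k\le2l$ by telescoping. Interpolation between $L^2$ and $L^\infty$ gives $\sum_k\|Q_kf\|_p^p\lesssim l\|f\|_p^p$. By Proposition 9,
$$\|\sup_kT_{k,j}Q_kf\|_p\lesssim l^{1/p}2^{-cj}\|f\|_p.$$

Put $y_k=2^{-k}\Lambda$. If $y_k\le1$, then $|\varphi_\lambda-1|\lesssim y_k$ on $\mathcal R'$. If $y_k>1$, then $\lambda$ is gapped and $|\varphi_\lambda|^2\lesssim1/y_k$ on $\mathcal R'$, by (6). We may subtract from $F$ in (14) any function independent of $H$. Treating the two spectral ranges separately gives
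$$\|T_{k,j}f\|_2^2\lesssim2^{jr}\int\min(y_k,y_k^{-1})\,d\nu_f.$$
Also $1-q_k\lesssim\min\{1,\,4^{-l}(y_k^2+y_k^{-2})\}$. Separating the $k$ with $2^{-l/2}\le y_k\le2^{l/2}$ from the rest, we get
$$\sum_k\|T_{k,j}(1-Q_k)f\|_2^2\lesssim2^{jr-l/2}\|f\|_2^2.$$
Take $l=2(r+1)j$ and interpolate $\sup_kT_{k,j}(1-Q_k)$ with its $L^\infty$ bound. ∎

By (12), Lemma 8 and Proposition 10, the maximal inequality on $\mathfrak a^+$ holds for nice $f$ when $2<p<\infty$.

If $\iota=1$, it also holds for $p=2$. In that case interpolate the $L^2$ bound $2^{-c'j}$ with the $L^{3/2}$ bound $2^{jr}$ from (12). The sum over $j$ then converges for all $p\le2$ sufficiently close to $2$.

## 6. Regular orbits and rays

We prove the maximal inequalities in Theorem 3. By §5 we may assume $p\le2$.

**(a)** Put $\Pi(y)=\prod_{\alpha>0}(1+|\alpha(y)|)^{m_\alpha}$, a $W$-invariant function. On the region where all simple roots are at least $1/2$, Proposition 4 gives
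$$|\Phi(H)|^2\lesssim e^{-c|H|}\,\Pi(\xi)^{-1}.$$
There, (2) has the form $\partial_v\Phi_w=i\langle w\xi,v\rangle\Phi_w+(B_v(H)\Phi)_w$. For unit $v$, the matrix $B_v$ and all its derivatives are bounded, uniformly in $\lambda$.

Cover the set in (a) by unit cubes in the simple-root coordinates. For the cube centred at $H_0$, let $\vartheta$ be a translate of a fixed cutoff, equal to $1$ on the cube and supported in the above region.

Taking Fourier transforms in $H$, the system expresses $\langle y-w\xi,v\rangle\widehat{\vartheta\Phi_w}(y)$ as a finite sum of terms $\widehat{\vartheta'\Phi_{w'}}(y)$. The new cutoffs $\vartheta'$ are supported in $\operatorname{supp}\vartheta$ and have bounded derivatives. Choose $v$ parallel to $y-w\xi$ and iterate. For every $m$ this gives
$$|\widehat{\vartheta\Phi}(y)|^2\lesssim_m e^{-c|H_0|}\,\Pi(\xi)^{-1}\big(1+\operatorname{dist}(y,W\xi)\big)^{-m}.$$
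Since $\Pi(y)\lesssim\Pi(\xi)(1+\operatorname{dist}(y,W\xi))^{n}$, it follows that
$$\int|\widehat{\vartheta\varphi_\lambda}|^2\,\Pi\lesssim e^{-c|H_0|}.\tag{16}$$

Next, $\Pi^{-s}$ is integrable for $s>r/(n-r)$. Indeed, put $\hat\alpha=\alpha/|\alpha|$ and $c_\alpha=m_\alpha r/(n-r)$. Irreducibility and a trace computation give $\sum_{\alpha>0}c_\alpha\,\hat\alpha\otimes\hat\alpha=\mathrm{Id}$. Under this condition, the geometric Brascamp–Lieb inequality [Ba] states that
$$\int\prod_\alpha g_\alpha(\langle\hat\alpha,y\rangle)^{c_\alpha}dy\le\prod_\alpha\Big(\int g_\alpha\Big)^{c_\alpha}\qquad(g_\alpha\ge0).$$
Apply it with $g_\alpha(t)=(1+|t|)^{-s(n-r)/r}$. In particular, $E_j=\{2^j\le\Pi<2^{j+1}\}$ has measure $O(2^{js})$.

Let $F_0(H)=(A_H-P)f$ and $B_jf=\int_{E_j}|\widehat{\vartheta F_0}(y)|\,dy$. By Fourier inversion, $|F_0|\lesssim\sum_{j\ge0}B_jf$ on the cube. The trivial bound in $L^1$, and Cauchy–Schwarz with (16) in $L^2$, give
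$$\|B_jf\|_1\lesssim2^{js}\|f\|_1,\qquad\|B_jf\|_2\lesssim2^{j(s-1)/2}e^{-c|H_0|/2}\|f\|_2.$$
Hence $\|B_jf\|_p\lesssim2^{j(1+s-p)/p}e^{-c_p|H_0|}\|f\|_p$. This is summable over $j$ and over the cubes when $p>1+s$. Letting $s$ decrease to $r/(n-r)$ gives the range $p>n/(n-r)$.

**(b)** Let $v$ span the edge corresponding to $\ell_1$. If $\alpha(wv)\ne0$, then $|\alpha(w\xi)|\ge\ell_1$. So $D(te,\xi)\ge d(e)$ once $t\ell_1\ge C_e$, and Proposition 4 gives
$$|\Phi(te)|^2\lesssim \exp(-ct)\,\Lambda^{-d(e)}\qquad(t\ge1/2).$$
Along the ray, $\Phi$ satisfies a system of the same form as in (a). For singular $e$, this follows by passing to the limit from regular directions: the coefficient $\alpha(e)/(\exp(2t\alpha(e))-1)$ becomes $1/(2t)$ when $\alpha(e)=0$.

Repeat the proof of (a) in the single variable $t$, with $\Pi(y)=(1+|y|)^{d(e)}$. The frequencies $\langle w\xi,e\rangle$ are $O(\Lambda)$, so (16) holds. Now $\Pi^{-s}$ is integrable for $s>1/d(e)$, which gives $p>1+1/d(e)$. ∎

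## 7. General functions, convergence and products

**Borel functions.** Suppose the maximal inequality over a closed set $\mathcal S$ holds for nice functions in every action. By density it holds for every $f\in L^p$, with the supremum restricted to a countable subset of $\mathcal S$.

Take first $\Omega=G$. The full inequality then holds for $h\in C_c(G)$. It extends to lower semicontinuous $h\ge0$ by monotone convergence, and to all Borel $h\in L^p(G)$ by taking lower semicontinuous majorants. Approximation by $C_c(G)$ now shows that $H\mapsto A_Hh(g)$ is finite and continuous on $\mathcal S$ for almost every $g$. This statement is local, so it holds for $h\in L^p_{\rm loc}(G)$.

For a general action, apply this to $h(g)=f(xg)$, which lies in $L^p_{\rm loc}(G)$ for almost every $x$. The set of $x$ at which $H\mapsto A_Hf(x)$ fails to be finite and continuous is analytic, hence measurable. By Fubini's theorem and invariance of $\mu$, it is null. So the supremum may be taken over a countable dense set, and (M) follows.

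**Convergence for simple $G$.** Let $\mu$ be a probability measure. If the spectrum of $f\in L^2$ is gapped for some $c_0>0$, Proposition 4 gives $\int_{\mathfrak a}\|A_Hf\|_2\,dH<\infty$. Such functions and the invariant functions span a dense subspace of the $K$-invariant part of $L^2$. By Lemma 8, every $f\in L^2$ therefore satisfies
$$\int_{B(H,1)}|A_{H'}f-Pf|\,dH'\to0\quad\text{a.e. as }H\to\infty.$$
For nice $f$ the integrand is Lipschitz in $H'$, so $A_Hf\to Pf$ almost everywhere. Nice functions are dense in $L^p$, so (M) implies (C).

**Products.** Pull the action back to the direct product of the simple factors $G_1,\dots,G_s$. Then $A_H=A_{H_1}\cdots A_{H_s}$ and $P=P_1\cdots P_s$. Let $M_i$ be the maximal operator of $G_i$. Then $A_H|f|\le M_1\cdots M_sf$, which gives (M). If all $|H_i|\ge R$, telescoping gives
$$|A_Hf-Pf|\le\sum_iM_1\cdots M_{i-1}\Big(\sup_{|H_i|\ge R}|(A_{H_i}-P_i)P_{i+1}\cdots P_sf|\Big).$$
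By the simple case and dominated convergence, the right side tends to $0$ in $L^p$ as $R\to\infty$. This gives (C).

We have proved Theorem 1 and the positive assertions of Theorems 2 and 3.

## 8. Sharpness

We may let $G$ act through the adjoint group of one simple factor. So assume $G$ is simple and adjoint, and let $X=G/K$ have base point $o$.

Suppose that for each integer $T$ there are a compactly supported $0\le h_T\in L^p(X)$ and a nonempty open set $O_T\subset X$ with the following property:

$(*)$ for each $x\in O_T$, some $H\in\mathcal S$ with $|H|\ge T$ has $A_Hh_T(x)=\infty$.

By Borel's theorem, $G$ has a cocompact lattice $\Gamma$. Finitely many $G$-translates of $O_T$ cover a fundamental domain in $X$. Sum the corresponding translates of $h_T$ and periodize over $\Gamma$. This gives $f_T\in L^p(\Gamma\backslash G)$ for which $(*)$ holds at every point. With small enough $c_T>0$, the function $f=\sum c_Tf_T$ lies in $L^p$ and has $\limsup A_Hf=\infty$ everywhere, as $H\to\infty$ in $\mathcal S$. Thus (M) and (C) fail for this $p$ and all smaller exponents. It remains to construct $h_T$.

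**Theorem 3(a).** Let $s=\operatorname{dist}(o,y)$, and put $h(y)=s^{-(n-r)}/\log(1/s)$ for $0<s<1/2$ and $h=0$ otherwise. Then $h\in L^{n/(n-r)}(X)$.

Let $O_T$ consist of the points $go$ with $g^{-1}\in Ke^HK$, where $|H|>T$ and all simple roots exceed $1$ at $H$. The orbit $gKe^Ho$ is a manifold of dimension $n-r$ through $o$, and its invariant measure has a smooth positive density. Hence $A_Hh(go)=\infty$, because $\int_0^{1/2}ds/(s\log(1/s))$ diverges.

**Theorem 2.** For $SL_m(\mathbb R)$, realize $X$ as the positive definite matrices $x=gg^{\mathsf T}$ of determinant one. For $t>0$ let $e^{2H}=e^{-t/m}\operatorname{diag}(e^t,1,\dots,1)$. Then $A_Hh(x)$ is the mean of $h$ over the matrices
$$y=e^{-t/m}\big(x+(e^t-1)(gv)(gv)^{\mathsf T}\big),\qquad v\in S^{m-1}.$$
Let $O_T$ be a bounded open set on which $x_{11}$ is large, and choose $t=m\log x_{11}$, so that $|H|\ge T$. With $u=g^{\mathsf T}e_1/|g^{\mathsf T}e_1|$,
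$$y_{11}-1=(e^t-1)\langle u,v\rangle^2.$$
Let $b(s)=s^{-1/2}/\log(1/s)$ on $(0,1/2)$ and $b=0$ elsewhere. Put $h_T(y)=b(y_{11}-1)\mathbf 1_B(y)$, where $B$ is an open ball containing all these orbits. The function $y_{11}$ has no critical points on $X$ and $b\in L^2(\mathbb R)$, so $h_T\in L^2(X)$. But the mean of $b((e^t-1)\langle u,v\rangle^2)$ over the sphere is infinite, by the same divergent integral. This completes the proofs of Theorems 2 and 3. ∎

## References

[Ba] K. Ball, Volumes of sections of cubes and related problems, Lecture Notes in Math. 1376 (1989).

[BMMP] F. Brumley, S. Marshall, J. Matz, C. Peterson, Quantum ergodicity in the Benjamini–Schramm limit for locally symmetric spaces, arXiv:2604.01075.

[BN] L. Bowen, A. Nevo, Hyperbolic geometry and pointwise ergodic theorems, arXiv:1509.09218.

[CN] M. Cowling, A. Nevo, Uniform estimates for spherical functions on complex semisimple Lie groups, Geom. Funct. Anal. 11 (2001).

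[Co] M. Cowling, Sur les coefficients des représentations unitaires des groupes de Lie simples, Lecture Notes in Math. 739 (1979).

[CSWY] P. Chen, M. Shen, Y. Wang, L. Yan, The spherical maximal operators on hyperbolic spaces, arXiv:2408.02180.

[DKV] J. Duistermaat, J. Kolk, V. Varadarajan, Functions, flows and oscillatory integrals on flag manifolds and conjugacy classes in real semisimple Lie groups, Compositio Math. 49 (1983).

[DP] S. Dakshi, S. Pusti, Spherical and lacunary maximal operators on rank one Riemannian symmetric spaces of noncompact type, arXiv:2609.15514.

[GN] A. Gorodnik, A. Nevo, *The Ergodic Theory of Lattice Subgroups*, Princeton, 2010.

[He] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.

[Io] A. Ionescu, Fourier integral operators on noncompact symmetric spaces of real rank one, J. Funct. Anal. 174 (2000).

[Kn] A. Knapp, *Representation Theory of Semisimple Groups*, Princeton, 1986.

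[La] L. Langen, Uniform bounds on the Dunkl kernel, arXiv:2607.02176.

[Ma] S. Marshall, $L^p$ norms of higher rank eigenfunctions and bounds for spherical functions, arXiv:1106.0534.

[MNS] G. Margulis, A. Nevo, E. Stein, Analogs of Wiener's ergodic theorems for semisimple Lie groups II, Duke Math. J. 103 (2000).

[MSS] G. Mockenhaupt, A. Seeger, C. Sogge, Wave front sets, local smoothing and Bourgain's circular maximal theorem, Ann. of Math. 136 (1992).

[N1, N2] A. Nevo, Pointwise ergodic theorems for radial averages on simple Lie groups I, II, Duke Math. J. 76 (1994) and 86 (1997).

[N3] A. Nevo, Pointwise ergodic theorems for actions of groups, arXiv:math/0601222.

[NS] A. Nevo, E. Stein, Analogs of Wiener's ergodic theorems for semisimple groups I, Ann. of Math. 145 (1997).

[Op] E. Opdam, Harmonic analysis for certain representations of graded Hecke algebras, Acta Math. 175 (1995).

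[RJ] M. Rösler, M. de Jeu, Asymptotic analysis for the Dunkl kernel, J. Approx. Theory 119 (2002).

[Sc] B. Schapira, Contributions to the hypergeometric function theory of Heckman and Opdam, Geom. Funct. Anal. 18 (2008).

[WZ] Y. Wang, H.-W. Zhang, Lacunary spherical maximal operators on hyperbolic spaces, arXiv:2502.20739.
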